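\documentclass[11pt]{amsart}
\usepackage{amssymb}

\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{THMA}{Theorem A}
\newtheorem*{THMB}{Theorem B}
\newtheorem*{THMC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\BPn}{BP\langle n\rangle}
\newcommand{\En}{\widehat{E(n)}}

\title{Finiteness for the complex cobordism of classifying spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper proves the analogue for complex cobordism of the Venkov--Evens finite generation theorem. For every compact Lie group, the cobordism of the classifying space has a finite free resolution over the ring of Chern classes of a faithful representation, and it is detected at a finite chromatic height. The proof rests on an analogue of Landweber's filtration theorem for the equivariant cobordism of abelian compact Lie groups.
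\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group and $X$ a finite $G$--CW--complex. The mod--$p$ cohomology of the Borel construction $Y=EG\times_G X$ contains a subring for each chromatic height. These subrings were determined up to $F$--isomorphism by Green, Hunton and Schuster \cite{ghs} when $X$ is a point, and by Powell \cite{p06} in general. Once the height reaches the $p$--rank of $G$, they are all $F$--isomorphic to the whole cohomology ring.

This suggests that $Y$ carries only a finite amount of chromatic information. However, these results treat one height at a time, and they discard nilpotent elements. The aim here is to establish finiteness in complex cobordism, the theory which contains all heights, and to do so for every compact Lie group.

The model is the theorem of Venkov, Evens and Quillen \cite{ve,ev,q} that $H^*(Y)$ is finitely generated as a module over the Chern classes of a faithful representation of $G$. Its proof extends to complex-oriented theories with Noetherian coefficients. The ring $MU^*$ is not Noetherian. It is coherent, which suffices for finite complexes \cite{ad,cs}. For $Y$, coherence shows that each page of the Atiyah--Hirzebruch spectral sequence is finitely presented over the Chern classes, but it says nothing about the limit: new generators and relations might appear at infinitely many heights. The first result excludes this.

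\begin{THMA}
For $G$ a closed subgroup of $U(d)$ and $X$ a finite $G$--CW--complex, $MU^*(EG\times_G X)$ has a finite resolution by finitely generated free modules over
$$MU^*(BU(d))=MU^*[[c_1,\dots,c_d]].$$
\end{THMA}

In particular, $MU^*(BG)$ is topologically finitely generated as an $MU^*$--algebra. It also follows that the ring $MU^*(BG)\widehat\otimes_{MU^*}\Z$, the target of Totaro's refined cycle map \cite{to}, is finitely generated.

Finite generation was known for groups whose cobordism has been calculated, such as abelian groups \cite{l70}, orthogonal groups \cite{w84} and groups treated in \cite{ky}. The structure theory of Ravenel, Wilson and Yagita \cite{rwy} assumes that Morava $K$--theory is concentrated in even degrees, which fails for some finite groups \cite{kr,kl}. No earlier proof for arbitrary $G$, even finite, is known to the author.

The second result says that this one module determines the other chromatic theories. An $MU^*$--module is called \emph{$h$--regular} if, for every prime $p$, the sequence $p,v_1,\dots,v_{h-1}$ acts regularly on it. A Landweber exact module is $h$--regular for all $h$.

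\begin{THMB}
For $G$ and $X$ as in Theorem A and $Y=EG\times_G X$, there is an integer $h\geq 1$ with the following properties.
\begin{enumerate}
\item For every $MU$--module spectrum $E$ such that $E^*$ is $h$--regular,
$$E^*(BU(d))\otimes_{MU^*(BU(d))}MU^*(Y)\stackrel{\cong}{\longrightarrow}E^*(Y).$$
\item For every prime $p$ and every $n\geq h$, the natural maps
$$BP^*(Y)\twoheadrightarrow \BPn^*(Y)\hookrightarrow \En{}^*(Y)
\quad\text{and}\quad BP^*(Y)\hookrightarrow (L_{K(n)}BP)^*(Y)$$
are surjective or injective as indicated.
\end{enumerate}
\end{THMB}

Here $\En$ is the $I_n$--complete Johnson--Wilson spectrum. For an arbitrary space, Wilson's splitting theorem \cite{w73} gives the surjectivity in (2) only in a range of degrees. For elementary abelian groups, $\BPn$--cohomology was determined by Strickland \cite{st} and studied further by Powell \cite{p14}.

Both theorems are deduced from a statement about homotopical equivariant cobordism. It extends the finiteness theorems of \cite{ad,cs} and Landweber's filtration theorem \cite{l73}.

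\begin{THMC}
For $A$ an abelian compact Lie group and $X$ a finite $A$--spectrum, $MU_A^*(X)$ is a finitely presented $MU_A^*$--module. It has a finite filtration whose quotients are suspensions of modules $MU_A^*/\mathfrak p$, with $\mathfrak p$ a finitely generated invariant prime ideal. If $A$ is a torus, it has finite projective dimension.
\end{THMC}

The proof does not require the ring $MU_A^*$ to be coherent. Once the Euler classes are inverted, equivariant comodules are equivalent to ordinary comodules. A finitely generated invariant ideal therefore has the same localization as an ideal extended from $MU^*$. The discrepancy between the two ideals is supported on proper subgroups, where induction applies.

The description of the localized comodules is a key step in Hausmann and Meier's classification of the invariant primes of $MU_A^*$ \cite{hm}, which is the closest earlier work on the equivariant side. Equivariant Landweber exactness has been studied by Wisdom \cite{wi} and by Li \cite{li}. For Noetherian theories, stratifications of $E^*(BG)$ by abelian subgroups are due to Hopkins, Kuhn and Ravenel \cite{hkr} and to Greenlees and Strickland \cite{gs}.

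\section{Equivariant cobordism for abelian groups}

This section fixes notation and states the published results on which the proofs depend. Gradings are cohomological, and all modules and ideals are graded. Finiteness conditions on a comodule refer to the underlying module.

\subsection{The Lazard ring}

\begin{nota}
Write $L=MU^*$, and let $(L,\Gamma)$ be the Hopf algebroid of cooperations of $MU$. For a prime $p$, put $v_0=p$ and let $v_j\in L$ be the coefficient of $x^{p^j}$ in the $p$--series $[p](x)$. The ideals
$$I(p,m)=(v_0,\dots,v_{m-1}),\qquad 0\leq m<\infty,$$
are called \emph{Landweber ideals}. Each is an invariant prime ideal, generated by a regular sequence of length $m$.
\end{nota}

\begin{thm}\label{thm:landweber}
{\rm\cite{ad,l73}} The ring $L$ is coherent. Every finitely presented $\Gamma$--comodule has a finite filtration by subcomodules whose quotients are suspensions of modules $L/I$, with $I$ a Landweber ideal.
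\end{thm}

\subsection{Equivariant coefficient rings}

\begin{nota}
The letters $A$ and $B$ denote abelian compact Lie groups and $T$ denotes a torus. Subgroups are closed; they satisfy the descending chain condition, which justifies induction over subgroups.

Write $L_A=MU_A^*$ and $\Gamma_A=\pi^A_{-*}(MU_A\wedge MU_A)$. A character $V$ of $A$ has an Euler class $e_V\in L_A^2$. More generally, an \emph{Euler class of $A$} means a finite, possibly empty, product of classes $e_V$ with $V$ nontrivial. For an $L_A$--module $M$, let $\Phi M$ be the result of inverting all Euler classes, and let $M[f]$ be the kernel of multiplication by $f$. For an ideal $I\subset L$, write $L_A/I$ for $L_A/IL_A$.
\end{nota}

The rings $L_A$ and the classes $e_V$ are contravariantly functorial in $A$. The $L$--algebra structure is given by inflation from the trivial group.

\begin{thm}\label{thm:input}\ 
\begin{enumerate}
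\item {\rm\cite{lo,co}} The $L$--module $L_A$ is free and concentrated in even degrees.
\item {\rm\cite{cgk,hm}} The pair $(L_A,\Gamma_A)$ is a flat Hopf algebroid, which receives a morphism from $(L,\Gamma)$. For $B\subset A$, restriction is a morphism of Hopf algebroids and $\Gamma_B\cong L_B\otimes_{L_A}\Gamma_A$. On finite $A$--spectra, $MU_A^*(-)$ takes values in comodules.
\item {\rm\cite{td,si}} The ring $\Phi L_A$ is the coefficient ring of the geometric fixed point spectrum $\Phi^AMU_A$. As an $L$--algebra it has the form $L[e_V^{\pm1},b_{V,i}]$, where $V$ runs over the nontrivial characters and $i\geq1$.
\item {\rm\cite{td}} There is a multiplicative transformation of cohomology theories $MU_T^*(X)\to MU^*(ET\times_TX)$, which sends $e_V$ to the first Chern class of $V$.
\end{enumerate}
\end{thm}

Comodules over $(L_A,\Gamma_A)$ are called \emph{$A$--comodules}. By (1) and (2), $M_0\mapsto L_A\otimes_LM_0$ is an exact functor from $\Gamma$--comodules to $A$--comodules.

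\begin{lem}\label{lem:gysin}
Let $V$ be a nontrivial character of $A$, with kernel $B$. Restriction induces an isomorphism $L_A/e_V\cong L_B$. The module $L_A[e_V]$ is zero if $V$ has infinite order, and is free of rank one over $L_B$ otherwise. The kernel and cokernel of $e_V$ commute with $-\otimes_LM_0$, for every $L$--module $M_0$.
\end{lem}

\begin{proof}
Since $L_A$ is even, the Gysin sequence of the unit circle $S(V)$ is
$$0\to MU_A^{\mathrm{odd}}(S(V))\to L_A\stackrel{e_V}{\longrightarrow}L_A\to MU_A^{\mathrm{even}}(S(V))\to0 .$$
If $V$ has infinite order, then $S(V)=A/B$. Otherwise $S(V)$ has a $0$--cell and a $1$--cell, both of type $A/B$, and the cellular differential is $1-\gamma^*\colon L_B\to L_B$ for some $\gamma\in A$. This is zero, because the action of $A$ on $L_B$ extends to a torus containing $A$. In both cases all four terms are free over $L$, so the sequence splits over $L$.
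\end{proof}

By iteration, $L_A\to L_B$ is surjective with finitely generated kernel, for every subgroup $B\subset A$. Together with Theorem \ref{thm:input}(1), the lemma also gives the following.

\begin{cor}\label{cor:koszul}
Let $V_1,\dots,V_k$ be linearly independent characters of $T$ with common kernel $B$, and let $I=I(p,m)$. Then
$$e_{V_1},\dots,e_{V_k},v_0,\dots,v_{m-1}$$
is a regular sequence in $L_T$, with quotient $L_B/I$.
\end{cor}

Every subgroup of $T$ arises in this way. One can take $V_i=\tau_i^{a_i}$ with $a_i\geq1$, for a suitable basis $\tau_1,\dots,\tau_r$ of the character group.

\subsection{Twists and localization}

A \emph{line} is an $A$--comodule which is free of rank one as a module. Lines are invertible. A \emph{twist} of a comodule is its tensor product with a line; on underlying modules, twisting is a suspension.

By the Thom isomorphism, $\omega_V=\widetilde{MU}{}_A^*(S^V)$ is a line. The inclusion $S^0\to S^V$ induces a morphism $\omega_V\to L_A$ which sends a generator to $e_V$. Multiplication by an Euler class $f$ is therefore a morphism of comodules $\omega_f\otimes M\to M$, for a suitable line $\omega_f$. Consequently $M[f]$ and $fM$ are subcomodules of $M$, and $fM$ is a twist of $M/M[f]$. Moreover, $\Phi M$ is the filtered colimit of the comodules $\omega_f^{-1}\otimes M$.

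\begin{lem}\label{lem:descent}
{\rm(Compare \cite{hm}.)} The functor $M_0\mapsto\Phi L_A\otimes_LM_0$ is an equivalence from $\Gamma$--comodules to the $A$--comodules on which all Euler classes act bijectively. The module $M_0$ is finitely generated, or finitely presented, if and only if its image is so over $\Phi L_A$.
\end{lem}

\begin{proof}
The two units of $\Gamma_A$ send an Euler class to associate elements. The target is thus the category of comodules over the localized Hopf algebroid $(\Phi L_A,\Phi\Gamma_A)$. Geometric fixed points commute with smash products, and $\Phi^AMU_A$ is a free $MU$--module by Theorem \ref{thm:input}(3). Hence
$$\Phi\Gamma_A\cong\pi_{-*}(\Phi^AMU_A\wedge\Phi^AMU_A)\cong\Phi L_A\otimes_L\Gamma\otimes_L\Phi L_A .$$
So the localized Hopf algebroid is induced from $(L,\Gamma)$ along the faithfully flat map $L\to\Phi L_A$. Both assertions follow by faithfully flat descent (see \cite{ho}).
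\end{proof}

\section{Coherent comodules}

This section shows that the cohomology of finite $A$--spectra lies in an abelian category of finitely presented comodules.

\subsection{Generalities}

\begin{defn}
An $A$--comodule is \emph{coherent} if it is finitely generated and each of its finitely generated subcomodules is finitely presented.
\end{defn}

\begin{lem}\label{lem:formal}\ 
\begin{enumerate}
\item The coherent $A$--comodules are closed under kernels, images, cokernels, extensions and twists.
\item For $B\subset A$, the $B$--comodules are the $A$--comodules annihilated by the kernel of $L_A\to L_B$, and the two notions of coherence agree.
\item If $L_A$ is coherent, then so is $L_A\otimes_LM_0$ for every finitely presented $\Gamma$--comodule $M_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A finitely generated subcomodule of a coherent comodule is coherent. This applies to the image of a morphism of coherent comodules. The image is then finitely presented, so the kernel is finitely generated and hence coherent. A finitely generated subcomodule of the cokernel has finitely generated preimage in the target. It is thus the quotient of a finitely presented module by a finitely generated one.

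Let $0\to M'\to M\to M''\to0$ be exact with $M'$ and $M''$ coherent, and let $K\subset M$ be a finitely generated subcomodule. Its image in $M''$ is finitely presented, so $K\cap M'$ is finitely generated, hence finitely presented. Therefore $K$ is finitely presented. Finally, twisting preserves the lattice of subcomodules.

(2) This follows from Theorem \ref{thm:input}(2), since $L_A\to L_B$ is surjective with finitely generated kernel.

(3) By (1), $L_A/I$ is coherent for every Landweber ideal $I$. Apply Theorem \ref{thm:landweber} and the flatness of $L_A$ over $L$.
\end{proof}

\subsection{The coherence theorem}

\begin{thm}\label{thm:coherent}
For every abelian compact Lie group $A$, the comodule $L_A$ is coherent.
\end{thm}

\begin{proof}
By induction, assume the result for all proper subgroups of $A$. The first step is the following assertion.
\begin{itemize}
\item[$(*)$] If $M_0$ is a finitely presented $\Gamma$--comodule, $N=L_A\otimes_LM_0$ and $f$ is an Euler class of $A$, then $N[f]$ and $N/fN$ are coherent.
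\end{itemize}
For $f=1$ both are zero. Suppose that $f=e_V$ and put $B=\ker V$. By Lemma \ref{lem:gysin}, $N/fN=L_B\otimes_LM_0$, and $N[f]=L_A[e_V]\otimes_LM_0$ is either zero or a twist of this $B$--comodule. These are coherent by the inductive hypothesis and Lemma \ref{lem:formal}.

For $f=f_1f_2$, there is an exact sequence
$$0\to N[f_1]\to N[f]\to N[f_2]\to N/f_1N\to N/fN\to N/f_2N\to0,$$
which becomes a sequence of comodules after twisting its terms. Induction on the number of factors of $f$ proves $(*)$.

Now let $J\subset L_A$ be a finitely generated subcomodule. By Lemma \ref{lem:descent}, $\Phi J=J_0\cdot\Phi L_A$ for a finitely generated invariant ideal $J_0\subset L$. Since $L$ is a coherent ring, $J_0$ and $L/J_0$ are finitely presented. The ideal
$$N=J_0L_A\cong L_A\otimes_LJ_0$$
is therefore finitely presented. The ideals $J$ and $N$ are finitely generated and have the same localization, so there is an Euler class $f$ with $fN\subset J$ and $fJ\subset N$. Thus
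$$fN\subset J\subset J',\qquad\text{where } J'=\{z\in L_A\mid fz\in N\}.$$

The comodule $J'/fN$ is an extension of $(L_A\otimes_LL/J_0)[f]$ by $N/fN$, so it is coherent by $(*)$. Its finitely generated subcomodule $J/fN$ is therefore finitely presented. The module $fN$ is a suspension of $N/N[f]$, which is finitely presented because $N[f]$ is finitely generated, again by $(*)$. Hence $J$ is finitely presented.
\end{proof}

\begin{cor}\label{cor:finite}
For $X$ a finite $A$--spectrum, the comodule $MU_A^*(X)$ is coherent.
\end{cor}

\begin{proof}
The comodule $MU_A^*(A/B)=L_B$ is the quotient of $L_A$ by a finitely generated subcomodule, so it is coherent. By Lemma \ref{lem:formal}(1), the finite $A$--spectra with coherent cohomology form a thick subcategory.
\end{proof}

\section{Filtrations of coherent comodules}

This section shows that coherent comodules are built from the modules $L_B/I$. A first filtration is enough for Theorems A and B. It is refined to a filtration by prime quotients in Section \ref{sec:prime}.

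\subsection{A first filtration}

\begin{defn}
An $A$--comodule is \emph{negligible} if it is coherent and annihilated by an Euler class of $A$.
\end{defn}

If $e_{V_1}\cdots e_{V_k}$ annihilates a coherent comodule $M$, then the subcomodules $e_{V_1}\cdots e_{V_j}M$ give a finite filtration whose quotients are annihilated by a single class $e_{V_i}$. A negligible comodule is therefore an iterated extension of coherent comodules over proper subgroups.

\begin{prop}\label{prop:weak}
Every coherent $A$--comodule has a finite filtration by coherent subcomodules in which each quotient is a twist of a $B$--comodule $f\cdot(L_B/I)$. Here $B$ is a subgroup of $A$, $f$ is an Euler class of $B$ and $I$ is a Landweber ideal.
\end{prop}

\begin{proof}
By induction on $A$, the result holds for negligible comodules. Let $M$ be coherent. By Lemma \ref{lem:descent}, $\Phi M\cong\Phi L_A\otimes_LM_0$ with $M_0$ finitely presented. Argue by induction on the length of a filtration of $M_0$ as in Theorem \ref{thm:landweber}. If $M_0=0$, then $M$ is negligible, because it is finitely generated.

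Otherwise the first stage of the filtration is a suspension of some $L/I$. It gives a morphism from a suspension of $L_A/I$ to $\Phi M$. Since $L_A/I$ is finitely presented, morphisms of comodules out of it commute with filtered colimits. The morphism therefore factors through a twist of $M$.

This yields a morphism $\alpha\colon N\to M$, with $N$ a twist of $L_A/I$, such that $\Phi\alpha$ is the inclusion of the first stage. The kernel of $\alpha$ is coherent and has zero localization, so it lies in $N[f]$ for some Euler class $f$. Consider the filtration
$$0\subset\alpha(N[f])\subset\alpha(N)\subset M .$$
The first quotient is negligible. The second is $N/N[f]$, which is a twist of $f\cdot(L_A/I)$. The third is coherent, and its localization corresponds to a $\Gamma$--comodule with a shorter filtration.
\end{proof}

\subsection{D\'evissage}

\begin{prop}\label{prop:devissage}
Let $\mathcal C$ be a class of $L_T$--modules which is closed under isomorphisms, suspensions, extensions and kernels of surjections. Suppose that $\mathcal C$ contains $L_B/I$ for all subgroups $B\subset T$ and all Landweber ideals $I$. Then $\mathcal C$ contains every coherent $T$--comodule.
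\end{prop}

\begin{proof}
It is shown by induction on $B\subset T$ that $\mathcal C$ contains all coherent $B$--comodules. The inductive hypothesis covers coherent comodules over proper subgroups of $B$, and hence negligible $B$--comodules. For $N=L_B/I$ and $f$ an Euler class of $B$, the comodule $N/fN$ is negligible. Thus $fN=\ker(N\to N/fN)$ lies in $\mathcal C$. Now apply Proposition \ref{prop:weak}.
\end{proof}

\begin{cor}\label{cor:perfect}
Every coherent $T$--comodule has a finite resolution by finitely generated projective $L_T$--modules.
\end{cor}

\begin{proof}
The modules with such a resolution have the closure properties of Proposition \ref{prop:devissage}. They include the $L_B/I$, which are resolved by Koszul complexes by Corollary \ref{cor:koszul}.
\end{proof}

\begin{cor}\label{cor:inflation}
For $B\to B'$ a surjection of abelian compact Lie groups, the functor $L_B\otimes_{L_{B'}}-$ is exact on coherent $B'$--comodules.
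\end{cor}

\begin{proof}
Embed $B$ in a torus $T$, and let $T'$ be the quotient of $T$ by $\ker(B\to B')$. Then $B$ is the preimage of $B'\subset T'$. Linearly independent characters of $T'$ remain so on $T$. By Corollary \ref{cor:koszul}, it follows that $L_B=L_T\otimes_{L_{T'}}L_{B'}$, and that
$$\Tor_j^{L_{T'}}(L_T,M)=0\qquad\text{for all }j>0$$
whenever $M=L_{B''}/I$ with $B''\subset T'$. By Proposition \ref{prop:devissage}, this vanishing holds for every coherent $T'$--comodule $M$.
\end{proof}

\subsection{Prime filtrations}\label{sec:prime}

\begin{nota}
For $I$ a Landweber ideal, let $D(B,I)$ be the image of $L_B/I$ in $\Phi(L_B/I)$. By Theorem \ref{thm:input}(3), this is an integral domain containing $L/I$, in which every Euler class of $B$ is nonzero. Let $f_B$ be the product of the classes $e_V$ over the finitely many nontrivial characters of $B$ of finite order.
\end{nota}

By Lemma \ref{lem:gysin}, the Euler classes of characters of infinite order act injectively on $L_B/I$. The kernel of $L_B/I\to D(B,I)$ is thus the $f_B$--power torsion.

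The next result bounds this torsion. Its proof is modelled on Drinfeld's construction of level structures \cite{dr}; generators for invariant primes are also studied in \cite{hm}.

\begin{prop}\label{prop:bounded}
The kernel of $L_B/I\to D(B,I)$ is annihilated by $f_B^k$ for some $k$. Hence $D(B,I)$ is a twist of $f_B^k\cdot(L_B/I)$, and it is coherent.
\end{prop}

\begin{proof}
Use induction on the number of components of $B$. If $B$ is connected, the kernel is zero. Otherwise choose a subgroup $C$ of prime order $q$ outside the identity component, and a character $\tau$ of finite order which is nontrivial on $C$. The group $B'=B/C$ has fewer components than $B$, and $\tau^q$ is inflated from a character $\chi$ of $B'$.

Put $\tilde B=B'\times S^1$, and write $\tau$ also for the projection to $S^1$. Then $B$ embeds in $\tilde B$ as the kernel of $\tau^q\chi^{-1}$. So $L_B=L_{\tilde B}/g$, where $g=e_{\tau^q\chi^{-1}}$. Set
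$$D'=D(B',I),\qquad \tilde D=L_{\tilde B}\otimes_{L_{B'}}D',\qquad\text{so that}\quad\tilde D/g=L_B\otimes_{L_{B'}}D' .$$
By induction, $D'$ is coherent and a twist of it embeds in $L_{B'}/I$. Corollary \ref{cor:inflation} then has two consequences:
\begin{enumerate}
\item[(a)] $f_{B'}$ acts injectively on $\tilde D/g$;
\item[(b)] $\tilde D$ embeds in a suspension of $L_{\tilde B}/I$, so the Euler classes of characters of $\tilde B$ of infinite order act injectively on $\tilde D$.
\end{enumerate}

For each character $\psi$ of $B'$ of finite order, including the trivial one, put $\epsilon_\psi=e_{\tau\psi}$. This acts injectively on $\tilde D$ by (b). The kernel of $\tau\psi$ projects isomorphically to $B'$, so $\tilde D/\epsilon_\psi\cong D'$ is a domain.

The element $g$ is divisible in $\tilde D$ by only finitely many powers of $\epsilon_\psi$. Indeed, $\tau^q\chi^{-1}=(\tau\psi)^q\rho$, where $\rho=\psi^{-q}\chi^{-1}$. If $\rho$ is nontrivial, then $g$ reduces to $e_\rho\neq0$ in $D'$. If $\rho$ is trivial, then $g$ is inflated from the circle along $\tau\psi$. By Lemma \ref{lem:gysin} and Theorem \ref{thm:input}(4), its expansion in powers of $\epsilon_\psi$ is then the series $[q](x)\in L[[x]]$. This series has a coefficient outside $I$, and $L/I\subset D'$.

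It is therefore possible to write
$$g=\theta\cdot\prod_\psi\epsilon_\psi^{\mu_\psi}\quad\text{in }\tilde D,$$
with $\theta$ nonzero in each of the domains $\tilde D/\epsilon_\psi$. Each $\epsilon_\psi$ acts injectively on $\tilde D/\theta$: an equation $\epsilon_\psi z=\theta y$ forces $y\in\epsilon_\psi\tilde D$, and hence $z\in\theta\tilde D$. Multiplication by $\prod\epsilon_\psi^{\mu_\psi}$ embeds $\tilde D/\theta$ in $\tilde D/g$, so $f_{B'}$ also acts injectively on $\tilde D/\theta$, by (a).

Let $V$ be a nontrivial character of $B$ of finite order. Either $V$ is inflated from $B'$, or some power $V^j$, with $j$ prime to the order of $V$, has the form $\tau\psi$. In the second case $V$ and $\tau\psi$ have the same kernel in $B$, so their Euler classes generate the same ideal of $L_B$. It follows that $f_B$ acts injectively on $\tilde D/\theta$.

The kernel of the composite
$$L_B/I\twoheadrightarrow\tilde D/g\twoheadrightarrow\tilde D/\theta$$
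therefore contains all the $f_B$--power torsion. The kernel of the first map is annihilated by a power of $f_{B'}$, and that of the second by $\prod\epsilon_\psi^{\mu_\psi}$. In $L_B$, both of these elements divide a power of $f_B$.
\end{proof}

\begin{thm}\label{thm:filtration}
Every coherent $A$--comodule has a finite filtration by coherent subcomodules whose quotients are twists of comodules $D(B,I)$, with $B\subset A$ and $I$ a Landweber ideal.
\end{thm}

\begin{proof}
By induction on $A$ and Proposition \ref{prop:weak}, it suffices to treat $fN$, where $N=L_A/I$. With $k$ as in Proposition \ref{prop:bounded}, the subcomodule $ff_A^kN\subset fN$ is a twist of $D(A,I)$. The quotient is negligible, so the inductive hypothesis applies to it.
\end{proof}

\begin{proof}[Proof of Theorem C]
Each $D(B,I)$ is a domain and a finitely presented quotient comodule of $L_A$. It is therefore the quotient by a finitely generated invariant prime ideal. Now combine Corollary \ref{cor:finite}, Theorem \ref{thm:filtration} and Corollary \ref{cor:perfect}.
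\end{proof}

\section{Regular modules}

The passage to Borel cohomology requires base change to be exact on coherent comodules. This section supplies the necessary vanishing of $\Tor$ groups.

\subsection{Regularity and power series}

\begin{defn}
An $L$--module $\Lambda$ is \emph{$h$--regular} if $v_j$ acts injectively on $\Lambda/I(p,j)\Lambda$, for every prime $p$ and every $0\leq j<h$.
\end{defn}

Write $\Lambda[[x]]$ for the graded module of power series, with $x$ in degree two. The functor $\Lambda\mapsto\Lambda[[x]]$ is exact, and it commutes with reduction modulo a finitely generated ideal of $L$. It therefore preserves $h$--regularity. The next lemma is a truncated form of an argument of Landweber \cite{l70}.

\begin{lem}\label{lem:regular}
Let $\Lambda$ be $h$--regular, with $h\geq1$, and let $a\geq1$. Then $[a](x)$ acts injectively on $\Lambda[[x]]$, and the quotient is $(h-1)$--regular.
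\end{lem}

\begin{proof}
Fix $p$ and put $\Lambda_j=\Lambda/I(p,j)\Lambda$. Modulo $I(p,j)$, the lowest coefficient of $[a](x)$ is $a$ if $j=0$. If $j>0$, it is a power of $v_j$ multiplied by an integer prime to $p$. Hence $[a](x)$ acts injectively on $\Lambda_j[[x]]$ for all $j<h$.

For $j<h-1$, apply the snake lemma to multiplication by $[a](x)$ on
$$0\to\Lambda_j[[x]]\stackrel{v_j}{\longrightarrow}\Lambda_j[[x]]\to\Lambda_{j+1}[[x]]\to0 .$$
It shows that $v_j$ acts injectively on $\Lambda_j[[x]]/[a](x)$.
\end{proof}

\subsection{Vanishing of Tor}

\begin{nota}
For $T$ a torus of rank $r$, let $S=MU^*(BT)$; this is an $L_T$--algebra by Theorem \ref{thm:input}(4). For an $L$--module $\Lambda$, let $\Lambda_T$ be the completion of $\Lambda\otimes_LS$ for the skeletal filtration of $S$. Any basis of the character group gives identifications $S=L[[x_1,\dots,x_r]]$ and $\Lambda_T=\Lambda[[x_1,\dots,x_r]]$. For an $MU$--module spectrum $E$, one has $E^*(BT)=(E^*)_T$.
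\end{nota}

\begin{prop}\label{prop:tor}
For every coherent $T$--comodule $M$, there is an integer $h$ such that
$$\Tor_j^{L_T}(\Lambda_T,M)=0$$
for all $j>0$ and all $h$--regular $L$--modules $\Lambda$.
\end{prop}

\begin{proof}
The modules $M$ for which such an $h$ exists have the closure properties of Proposition \ref{prop:devissage}. It thus suffices to treat $M=L_B/I(p,m)$. Choose coordinates in which $B$ is the common kernel of $\tau_1^{a_1},\dots,\tau_k^{a_k}$. By Corollary \ref{cor:koszul}, the $\Tor$ groups are the Koszul homology of the sequence
$$[a_1](x_1),\dots,[a_k](x_k),v_0,\dots,v_{m-1}$$
on $\Lambda[[x_1,\dots,x_r]]$. Take $h=k+m$. By $k$ applications of Lemma \ref{lem:regular}, the first $k$ elements act regularly and the quotient is $m$--regular. The whole sequence therefore acts regularly.
\end{proof}

\section{Borel cohomology}

Theorems A and B are proved first for a torus. The general case then follows by the flag bundle argument of \cite{q}.

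\subsection{Tori}

For an $MU$--module spectrum $E$ and a finite $T$--CW--complex $Z$, Theorem \ref{thm:input}(4) and the module structure give a natural map
$$\kappa_Z\colon E^*(BT)\otimes_{L_T}MU_T^*(Z)\to E^*(ET\times_TZ).$$

\begin{prop}\label{prop:torus}
There is an integer $h$, depending only on $Z$, such that $\kappa_Z$ is an isomorphism whenever $E^*$ is $h$--regular.
\end{prop}

\begin{proof}
Suppose first that $Z=T/B$, and use the coordinates from the proof of Proposition \ref{prop:tor}. The space $ET\times_TZ$ is obtained from $BT$ by a tower of circle bundles, with Euler classes $[a_i](x_i)$. If $E^*$ is $k$--regular, these classes act regularly on $E^*(BT)$, by Lemma \ref{lem:regular}. The Gysin sequences then identify $E^*(ET\times_TZ)$ with the quotient, which is $E^*(BT)\otimes_{L_T}L_B$.

In general, let $Z$ be obtained from $Z'$ by attaching one cell. The images of the three maps in the long exact $MU_T^*$--sequence of the pair $(Z,Z')$ are coherent, by Corollary \ref{cor:finite}. Choose $h$ so that Proposition \ref{prop:tor} applies to these images, and so that the present assertion holds for $Z'$ and for the orbit type of the cell. The sequence then remains exact after tensoring with $E^*(BT)$, and the five lemma completes the induction.
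\end{proof}

\begin{cor}\label{cor:torus}
The $S$--module $MU^*(ET\times_TZ)$ has a finite resolution by finitely generated projective modules. Moreover, there is an integer $h$ such that
$$\Tor_j^S(\Lambda_T,MU^*(ET\times_TZ))=0$$
for all $j>0$ and all $h$--regular $\Lambda$.
\end{cor}

\begin{proof}
By Corollary \ref{cor:perfect}, $MU_T^*(Z)$ has a finite resolution $P_\bullet$ by finitely generated projective $L_T$--modules. The module $L$ is $h$--regular for every $h$. By Propositions \ref{prop:tor} and \ref{prop:torus}, $S\otimes_{L_T}P_\bullet$ is therefore a resolution of $MU^*(ET\times_TZ)$. The $\Tor$ groups in question are the homology of $\Lambda_T\otimes_{L_T}P_\bullet$, so they vanish by Proposition \ref{prop:tor}.
\end{proof}

\subsection{Compact Lie groups}

\begin{nota}
Fix $G\subset U(d)$ and a finite $G$--CW--complex $X$, and put $Y=EG\times_GX$. Let $T\subset U(d)$ be the diagonal torus and let $R=L[[c_1,\dots,c_d]]$. For an $L$--module $\Lambda$, write $\Lambda[[c]]$ for $\Lambda[[c_1,\dots,c_d]]$. Put $Z=U(d)\times_GX$.
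\end{nota}

The $T$--space $Z$ is built from finitely many cells $U(d)/H\times D^j$. Each $U(d)/H$ is a compact smooth $T$--manifold, and hence a finite $T$--CW--complex \cite{il}. So $Z$ has the $T$--homotopy type of a finite $T$--CW--complex.

The projection $ET\times_TZ\to Y$ is the flag bundle of the vector bundle defined by $G\subset U(d)$. The ring $S$ is a free $R$--module of rank $d!$, with a basis containing $1$. By the projective bundle theorem,
\begin{equation}\label{eq:flag}
E^*(ET\times_TZ)\cong S\otimes_RE^*(Y)\qquad\text{and}\qquad\Lambda_T\cong S\otimes_R\Lambda[[c]],
\end{equation}
for every $MU$--module spectrum $E$ and every $L$--module $\Lambda$.

\begin{proof}[Proof of Theorem A]
By Corollary \ref{cor:torus}, $MU^*(ET\times_TZ)$ has a finite resolution by finitely generated projective $S$--modules. These are also finitely generated and projective over $R$. The existence of such a resolution passes to direct summands, and $MU^*(Y)$ is a direct summand by \eqref{eq:flag}.

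It remains to see that a finitely generated graded projective $R$--module $P$ is free. The quotient $P/(c_1,\dots,c_d)P$ is projective over the connected graded $\Z$--algebra $L$, so it is free. A basis lifts to a basis of $P$, because the $c_i$ lie in the graded Jacobson radical of $R$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Choose $h\geq1$ so that Proposition \ref{prop:torus} and Corollary \ref{cor:torus} hold for $Z$. Suppose that $E^*$ is $h$--regular. Applying Proposition \ref{prop:torus} to both $MU$ and $E$ gives an isomorphism
$$E^*(BT)\otimes_SMU^*(ET\times_TZ)\cong E^*(ET\times_TZ).$$
By \eqref{eq:flag}, this is obtained from the map in (1) by the faithfully flat base change $R\to S$. This proves (1). In the same way, Corollary \ref{cor:torus} gives
\begin{equation}\label{eq:tor}
\Tor_1^R(\Lambda[[c]],MU^*(Y))=0\qquad\text{for every $h$--regular }\Lambda.
\end{equation}

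Let $n\geq h$. The coefficients of $BP$, $\BPn$, $\En$ and $L_{K(n)}BP$ are all $n$--regular, so (1) applies to these theories. The surjectivity in (2) follows from that of $BP^*[[c]]\to\BPn^*[[c]]$.

For the injections, let $\Lambda'\to\Lambda$ be either of the maps
$$\BPn^*\to(v_n^{-1}\BPn^*)^\wedge_{I(p,n)},\qquad BP^*\to(v_n^{-1}BP^*)^\wedge_{I(p,n)},$$
whose targets are the coefficients of $\En$ and $L_{K(n)}BP$. This map is injective modulo $I(p,j)$ for each $j\leq n$. By the snake lemma, its cokernel is $n$--regular. Applying \eqref{eq:tor} to the cokernel shows that
$$\Lambda'[[c]]\otimes_RMU^*(Y)\to\Lambda[[c]]\otimes_RMU^*(Y)$$
is injective. By (1), this is the required map.
\end{proof}

\subsection{Consequences for singular cohomology}

Let $MU^*(Y)\widehat\otimes_{MU^*}\Z$ be the quotient of $MU^*(Y)$ by the closure, in the skeletal topology, of the ideal generated by $MU^{<0}$.

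\begin{cor}
The ring $MU^*(Y)\widehat\otimes_{MU^*}\Z$ is a finitely generated module over $\Z[c_1,\dots,c_d]$. In particular, it is a finitely generated ring.
\end{cor}

\begin{proof}
The kernel of $R\to\Z[c_1,\dots,c_d]$ maps into the closed ideal in question. The ring is therefore a quotient of $\Z[c_1,\dots,c_d]\otimes_RMU^*(Y)$, and Theorem A applies.
\end{proof}

Following \cite{ghs,p06}, let $H_E^*(Y)\subset H^*(Y;\F_p)$ be the subring generated by the classes pulled back from the spaces in the $\Omega$--spectrum of $E$. For $E=BP$, this subring is determined exactly at a finite height.

\begin{cor}
For $h$ as in Theorem B and $n\geq h$, the subring $H^*_{BP}(Y)$ is the image of $\BPn^*(Y)\to H^*(Y;\F_p)$.
\end{cor}

\begin{proof}
By Theorem B(2), this image equals the image of $BP^*(Y)$, which is a subring of $H^*_{BP}(Y)$. Conversely, the spaces in the $\Omega$--spectrum of $BP$ have free $p$--local homology \cite{w73}. All their mod--$p$ cohomology classes therefore lift to $BP$--cohomology, and so do the pullbacks of these classes to $Y$.
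\end{proof}

\begin{exam}
Let $\Pi$ be a discrete group which has a torsion-free normal subgroup $\Pi'$ of finite index, and a cocompact model $\underline E\Pi$ for proper actions. Then $B\Pi$ is the Borel construction for the action of $\Pi/\Pi'$ on the finite complex $\underline E\Pi/\Pi'$. Theorems A and B therefore hold for $B\Pi$.
\end{exam}

\begin{rem}
For $G$ abelian with $k$ cyclic factors in its group of components and $X$ a point, Lemma \ref{lem:regular} shows that $h=\max(k,1)$ suffices in Theorem B. The calculations of \cite{st} for elementary abelian groups show that $h$ must grow with the rank. The proof gives no formula for $h$ in general.
\end{rem}

\end{document}
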